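# Bogomolov's programme for complete local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a complete normal local domain of dimension at least three, with algebraically closed residue field of characteristic zero. We prove that the pro-$\ell$ abelian-by-central Galois group of its fraction field determines $R$ functorially. Hence so does the absolute Galois group. For instance, every outer automorphism of the absolute Galois group of $\mathbb C((x,y,z))$ comes from a unique field automorphism.

## 1. Introduction/Motivation

We first fix the language in which the problem is stated.

**Notations/Remarks 1.1.**

- $\ell$ is a fixed prime number.
- A *germ* is a complete normal Noetherian local domain with algebraically closed residue field of characteristic $0$.
- $R,S$ are germs, with maximal ideals $\mathfrak m,\mathfrak n$, residue fields $k,l$ and fraction fields $K,L$. We set $d=\dim R$.
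- By Hensel's lemma, $R^\times$ is the group of divisible elements of $K^\times$. So $K$ contains all roots of unity, and every field isomorphism $K\to L$ maps $R$ onto $S$.
- For a field $F$, set $\Pi_F=\operatorname{Hom}(F^\times,\mathbb Z_\ell)$. Its continuous $\mathbb Z_\ell$-dual is $\widehat F=\varprojlim F^\times/\ell^n$.
- After a choice of roots of unity, $\Pi_K$ is the maximal abelian pro-$\ell$ quotient of the absolute Galois group $G_K$. We write $\Pi^c_K\to\Pi_K$ for the maximal abelian-by-central pro-$\ell$ quotient.

Bogomolov [Bo] proposed that $\Pi^c_F$ should determine any function field $F$ of dimension at least two over an algebraically closed field. Over $\overline{\mathbb F}_p$ this was proved by Bogomolov–Tschinkel [BT2], [BT3] and Pop [P4]. The recent preprints [O1], [O2] treat all algebraically closed constant fields of characteristic different from $\ell$. We consider the same question for a singularity in place of a variety.

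**Local Bogomolov problem.** *Does $\Pi^c_K$, or at least $G_K$, determine the germ $R$ functorially?*

The Galois theory of these fields was studied by Harbater–Stevenson [HS] and Pop [P1]. Their results show that for $d\ge2$ every finite group is a quotient of $G_K$, so the finite quotients do not distinguish germs. To our knowledge no reconstruction theorem was known, even for $\mathbb C[[x,y,z]]$ and the full group $G_K$. The theorems on function fields do not apply, since $K$ has infinite transcendence degree over a coefficient field. Moreover, Kummer theory sees neither the units of $R$ nor the divisible part of its class group.

We solve the problem in all dimensions $d\ge3$, with no restriction on the normal singularity.

**Theorem 1.2 (Absolute form).** *Let $d\ge3$. Every isomorphism of profinite groups $\Phi:G_L\to G_K$ is induced by a unique isomorphism $\overline K\to\overline L$, and this isomorphism maps $R$ onto $S$. Thus $\operatorname{Isom}(R,S)\to\operatorname{Isom}(G_L,G_K)/\operatorname{Inn}(G_K)$ is bijective.*

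It follows from a statement which uses much less Galois information.

**Theorem 1.3 (Abelian-by-central form).** *Let $d\ge3$, and let $\Phi:\Pi_L\to\Pi_K$ be an isomorphism which lifts to an isomorphism $\Pi^c_L\to\Pi^c_K$. Then there is a unique pair consisting of $\epsilon\in\mathbb Z_\ell^\times$ and an isomorphism $\phi:R\to S$ such that $\Phi(\sigma)=\epsilon\cdot(\sigma\circ\phi)$ for all $\sigma\in\Pi_L$.*

Here is the deduction of Theorem 1.2. Let $K_1|K$ be finite Galois, and let $L_1|L$ correspond to it under $\Phi$. The normalizations of $R,S$ in these fields are germs, so Theorem 1.3 gives $\phi_1:K_1\to L_1$. Uniqueness implies $g\circ\phi_1=\phi_1\circ\Phi(g)$ for $g\in G_L$.

For $K_1\subset K_2$, equivariance shows that $\phi_2$ maps $K_1$ onto $L_1$. The image of $\Pi_{L_2}\to\Pi_{L_1}$ is open and $\Pi_{K_1}$ is torsion free, so uniqueness gives $\phi_2|_{K_1}=\phi_1$. The union of these maps induces $\Phi$. Any other isomorphism inducing $\Phi$ satisfies the conclusion of Theorem 1.3 at each finite level, so it is the same one.

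**Plan of the paper.** Section 2 recovers valuations from commuting pairs, following the pattern of [BT1], [P2], [P3]. Section 3 shows that divisors of functions go to divisors with finite support. Section 4 matches the multiplicities and compares the models of the two germs. Section 5 reconstructs completed regular local rings by projective geometry over Artinian rings; the use of projective geometry for reconstruction comes from [BT2], [P4], [KLOS]. Section 6 shows that the resulting local isomorphisms come from one isomorphism $R\to S$. No reconstruction theorem for function fields is used.

## 2. Commuting pairs and prime divisors

### 2.1. Basics on models

A *model* of $R$ is a normal integral scheme $Y$, projective and birational over $\operatorname{Spec}R$. Its reduced closed fibre is $Y_0$. We call $Y$ *snc* if it is regular and $Y_0$ is a simple normal crossing divisor. Closed points of models have residue field $k$ and local rings of dimension $d$. We freely use resolution and principalization [Hi], Zariski's connectedness theorem, and the fact that a connected proper $R$-scheme has connected closed fibre.

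A *prime divisor* is the normalized valuation $v:K^\times\to\mathbb Z$ of a codimension one point on some model. We regard it as an element of $\Pi_K$. It is *of the first kind* if its centre in $R$ has height one, and *vertical* if its centre is $\mathfrak m$. For any valuation $w$, we denote the value group by $wK$ and the residue field by $Kw$.

**Fact 2.1.**

1. [Ab] *If $R\subset\mathcal O_w$ and $w$ has centre $\mathfrak p$, then*
$$\operatorname{rat.rk}(wK)+\operatorname{td}(Kw|\kappa(\mathfrak p))\le\operatorname{ht}\mathfrak p.$$
*In case of equality we call $w$ Abhyankar; then $wK$ and $Kw|\kappa(\mathfrak p)$ are finitely generated. This holds for any Noetherian domain. By the dimension formula, the prime divisors of $R$ are the Abhyankar valuations with value group $\mathbb Z$.*
2. (Countable prime avoidance [SV].) *In a complete local ring, an ideal contained in a countable union of primes is contained in one of them.*
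3. *Let $A$ be the local ring of a closed point of a regular model, and let $v$ run over the prime divisors centred there. Then $c\in K$ lies in $A$ iff $v(c)\ge0$ for all $v$. It is integral over an ideal $I$ iff $v(c)\ge v(I)$ for all $v$.*

For 3), principalize $I$, separate zeros from poles, and use orders of vanishing at closed points.

For $\xi\in\widehat K$ and a regular model $Y$, the values $v(\xi)$ define a divisor $\operatorname{div}\xi$ on $Y$. It has countable support, and its coefficients tend to $0$ in $\mathbb Z_\ell$. If $y\in Y$ and $\sigma\in\Pi_K$ kills $\mathcal O_y^\times$, then
$$\sigma(\xi)=\sum_\pi v_\pi(\xi)\,\sigma(\pi),\tag{2.1}$$
where $\pi$ runs over the prime elements of $\mathcal O_y$ up to units. This is checked modulo $\ell^n$.

### 2.2. Commuting pairs

For a valuation $w$ of a field $F$, let $I_w\subset D_w\subset\Pi_F$ be the annihilators of $\mathcal O_w^\times$ and $1+\mathfrak m_w$. An element of some $I_w$ is called *valuative*. We say that $\sigma,\tau\in\Pi_F$ *commute* if
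$$\sigma(x)\tau(1-x)=\sigma(1-x)\tau(x)\quad\text{for all }x\ne0,1.$$

**Theorem 2.2** ([BT1], [To]). *Let $F$ have characteristic $0$ and contain $\mu_{\ell^\infty}$. Then $\sigma,\tau$ commute iff they have commuting lifts to $\Pi^c_F$. If so, there is a valuation $w$ with $\sigma,\tau\in D_w$ such that $\langle\sigma,\tau\rangle$ has cyclic image in $D_w/I_w$.*

The following consequences are standard, see [To]. Items 1)–4) hold for every field.

**Fact 2.3.**

1. *$I_w$ commutes with $D_w$.*
2. *If $w_1,w_2$ are incomparable, with finest common coarsening $w$, then $D_{w_1}\cap D_{w_2}\subset I_w$.*
3. *For valuative $\sigma\neq0$, let $w_\sigma$ be the coarsest valuation with $\sigma\in I_{w_\sigma}$. The centralizer of $\sigma$ is $D_{w_\sigma}$.*
4. *Nonzero valuative $\sigma,\tau$ commute iff $w_\sigma,w_\tau$ are comparable.*
5. *Let $F$ be as in Theorem 2.2, and $H\subset\Pi_F$ a finitely generated commutative submodule. Its valuative elements form a submodule $H_0$ of corank at most one. Further, $H_0\subset I_u$ and $H\subset D_u$ for a valuation $u$ which is trivial or of the form $w_\sigma$, $\sigma\in H_0$.*

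*Proof.* Item 1) is checked from the possible values of $x$ and $1-x$. Item 2) follows from the approximation theorem, which gives $\mathcal O_w^\times=(1+\mathfrak m_{w_1})(1+\mathfrak m_{w_2})$.

To 3): Let $w=w_\sigma$, let $\tau$ commute with $\sigma$, and let $x\in\mathfrak m_w$. If $\sigma(x)\ne0$, the commutation relation gives $\tau(1-x)=0$. Otherwise minimality of $w$ gives $y$ with $0<w(y)<w(x)$ and $\sigma(y)\neq0$. Then $(1-x)(1-y)=1-z$ with $w(z)=w(y)$, so again $\tau(1-x)=0$.

Item 4) follows from 1)–3). For 5), take the finest of the valuations of finitely many generators of $H_0$. Theorem 2.2 bounds the corank. $\square$

### 2.3. Recovering the prime divisors

For a valuation $u$ of $K$, let $u_0$ be its finest coarsening whose ring contains $R$.

**Lemma 2.4.**

1. *If $I_u\ne0$, then $u_0$ is nontrivial.*
2. *For $H\subset\Pi_K$ and $u$ as in Fact 2.3, 5), one has $\operatorname{rk}H\le d$. In case of equality, $u_0$ is Abhyankar.*

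*Proof.* The group $\Delta_0=u(R^\times)$ is divisible. Since $R$ is generated by its units, $u_0K=uK/\Delta$, where $\Delta$ is the convex hull of $\Delta_0$. Let $\mathfrak p$ be the centre of $u_0$.

If $\Delta\ne0$ and $x\in\mathfrak m\setminus\mathfrak p$, choose $c\in R^\times$ with $u(c)>u(x)$. Then $u(x)=u(x+c)\in\Delta_0$. So the valuation $\bar u=u/u_0$ has value group $\Delta_0$ on $\kappa(\mathfrak p)$. In particular, $uK$ is divisible if $u_0$ is trivial. This proves 1).

Put $t=\operatorname{td}(Ku_0|\kappa(\mathfrak p))$ and $t'=\operatorname{td}(Ku|\kappa(\mathfrak p)\bar u)$. The Abhyankar inequalities give
$$\operatorname{rk}I_u\le\operatorname{rat.rk}(uK/\Delta_0)\le\operatorname{rat.rk}(u_0K)+t-t'\le\operatorname{ht}\mathfrak p-t'.$$
The last term is at most $d-1$ unless $\mathfrak p=\mathfrak m$ and $t'=0$. In that case $Ku$ is algebraically closed, so $H\subset D_u=I_u$. Thus $\operatorname{rk}H\le d$, and equality forces equality throughout the display. $\square$

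A *flag* is a valuation $u$ with $R\subset\mathcal O_u$ and rational rank $d$. By Fact 2.1, it dominates $R$ and has $uK\cong\mathbb Z^d$. Regular parameters at any closed point of a regular model define a lexicographic flag. Hence **$d$ is the maximal rank of a commutative submodule of $\Pi_K$.**

**Proposition 2.5.** *Let $d\ge3$. An element $\sigma\neq0$ of $\Pi_K$ is a $\mathbb Z_\ell^\times$-multiple of a prime divisor iff it lies in a commutative submodule of rank $d$ and the centre of its centralizer is $\mathbb Z_\ell\sigma$.*

*Proof.* A prime divisor $v$ is refined by a flag, and its centralizer is $D_v$. The centre of $D_v$ maps into the centre of $D_v/I_v=\Pi_{Kv}$. The field $Kv$ has two distinct discrete valuations, so this centre is $0$ by Fact 2.3, 2), 3).

Conversely, let $\sigma$ have both properties. Its centralizer contains noncommuting elements $\tau_1,\tau_2$. Suppose that $\sigma$ is not valuative. Theorem 2.2 gives valuative elements $a_i\sigma+b_i\tau_i$ with $b_i\ne0$. They do not commute, so their valuations are incomparable. Fact 2.3, 2), 3) then show that $\sigma$ is valuative, a contradiction.

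So $w=w_\sigma$ is defined, and $I_w=\mathbb Z_\ell\sigma$. Choose a commutative $H\ni\sigma$ of rank $d$, with its valuation $u$ refining $w$. By Lemma 2.4, $u_0$ is Abhyankar and $w_0$ is a nontrivial coarsening of $u_0$. Hence $w_0K$ is free, and $I_{w_0}$ is a nonzero saturated submodule of $I_w$. It follows that $w=w_0$ and $wK\cong\mathbb Z$.

Let $\mathfrak q\subset\mathfrak p$ be the centres of $w$ and $u_0$. The Abhyankar inequalities for $u_0/w$ give
$$\operatorname{ht}\mathfrak p-1\le\operatorname{ht}(\mathfrak p/\mathfrak q)+\operatorname{td}(Kw|\kappa(\mathfrak q)).$$
So $w$ is Abhyankar. $\square$

**From now on $d\geq 3$ and $\Phi$ is as in Theorem 1.3.** Let $\psi:\widehat K\to\widehat L$ be its dual. We have shown that $\dim S=d$, and that there are a bijection $v\leftrightarrow v'$ of prime divisors and units $\epsilon_v\in\mathbb Z_\ell^\times$ with
$$v'(\psi\xi)=\epsilon_v\,v(\xi),\qquad\Phi(D_{v'})=D_v.$$
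Everything proved below also holds with $R$ and $S$ interchanged.

### 2.4. Flags

**Lemma 2.6.**

1. *Fix $f_1,\dots,f_d\in K^\times$. As $u$ runs over the flags, the index of $\sum\mathbb Z\,u(f_i)$ in $uK$ takes only finitely many finite values.*
2. *There is a bijection $u\leftrightarrow u'$ of flags with $\Phi(I_{u'})=I_u$.*

*Proof.* Choose a regular model on which the divisors of the $f_i$ have snc support. If the $u(f_i)$ are independent, then $u$ is centred at one of the finitely many points where $d$ components meet. Let $y_1,\dots,y_d$ be their equations there.

Each nonzero element of the local ring is a finite sum of distinct monomials in the $y_j$ with unit coefficients: use the minimal monomials of its power series expansion. Thus $u$ is monomial, and the $u(y_j)$ are a basis of $uK$. This proves 1).

Every flag $u$ has such a description. Given finitely many monomials, there are positive integer weights which order them as $u$ does, and these weights can be prescribed modulo $\ell^n$. The corresponding monomial valuations are multiples of prime divisors. So $I_u$ lies in the closure $\mathcal C$ of $\bigcup_v\mathbb Z_\ell v$.

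Conversely, let $\sigma\in\mathcal C$. By compactness of the Riemann–Zariski space in the patch topology, there is $w$ with $R\subset\mathcal O_w$ such that $\sigma(f)\ne0$ implies $w(f)\ne0$. Thus $\sigma\in I_w$.

For a flag $u'$ of $S$ we have $\Phi(I_{u'})\subset\mathcal C$. By Fact 2.3, 5), it lies in some $I_u$ with $R\subset\mathcal O_u$. It is saturated of rank $d$, so $u$ is a flag and equality holds. Finally, $u=w_\sigma$ for any $\sigma\in I_u$ which is injective on $uK$. So $I_u$ determines $u$. $\square$

## 3. Finiteness of supports

**Lemma 3.1.** *A prime divisor $v$ is vertical iff $v'$ is vertical.*

*Proof.* Suppose that $v$ is vertical and $v'$ has centre $\mathfrak p\ne\mathfrak n$. If $v'$ is of the first kind, then $S/\mathfrak p$ has uncountably many height one primes by Fact 2.1, 2). Otherwise $Lv'$ is a function field of positive dimension over the uncountable field $\kappa(\mathfrak p)$.

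In both cases $Lv'$ has uncountably many discrete valuations, with each element a unit at almost all of them. Hence $(Lv')^\times/\ell$ is uncountable. Since $\Pi_{Lv'}\cong\Pi_{Kv}$, the field $Kv$ is uncountable, and so is $k$.

Choose $g\in\mathfrak n\setminus\mathfrak p$ and put $\xi=\psi^{-1}(g)$, so that $v(\xi)=0$. Realize $v$ as a divisor $E$ on a regular model. As $k$ is uncountable, $E$ has a closed point outside the support of $\operatorname{div}\xi$. For a flag $u$ centred there, $I_u$ kills $\xi$ by (2.1). But $u'(g)>0$, a contradiction. $\square$

**Key Lemma 3.2.** *For $f\in K^\times$, the divisor of $\psi f$ has finite support on every regular model of $S$.*

*Proof.* Suppose not. Then there are distinct prime divisors $v'_j$ of the first kind with $n_j=v'_j(\psi f)\ne0$ and $n_j\to0$. Let $Z_j\subset\operatorname{Spec}S$ be the corresponding divisors. No $v_j$ is vertical, so Fact 2.1, 2) gives $g\in\mathfrak m$ with $v_j(g)=0$ for all $j$.

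Let $\mathcal D$ be the countable set of irreducible divisors of $\operatorname{Spec}S$ occurring in $\psi f$ or $\psi g$. Call the singular locus and the intersections of two distinct members of $\mathcal D$ *bad*. By Fact 2.1, 2), choose successively $h_1,\dots,h_{d-2}\in\mathfrak n$ so that their zero set has dimension two, meets each member of $\mathcal D$ in dimension one, and meets each bad set only in the closed point.

After passing to a subsequence, one two-dimensional component $V(\mathfrak p)$ of this zero set contains a one-dimensional $V(\mathfrak c_j)\subset Z_j$ for every $j$. The rings $S_{\mathfrak p}$ and $S_{\mathfrak c_j}$ are regular, and $Z_j$ is the only member of $\mathcal D$ through $\mathfrak c_j$.

Regular parameters of $S_{\mathfrak p}$ define a valuation $w$ with value group $\mathbb Z^{d-2}$ and residue field $\kappa(\mathfrak p)$. Refine it by a discrete valuation centred at $\mathfrak c_j$, and then by one centred at $\mathfrak n$. This gives a flag $u'_j$. In $\mathbb Z_\ell^{d-2}\times\mathbb Z_\ell\times\mathbb Z_\ell$, formula (2.1) yields
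$$u'_j(\psi f)=(0,\,n_ji_j,\,*),\qquad u'_j(\psi g)=(0,\,0,\,m_j),$$
with positive integers $i_j$. Moreover $m_j\ne0$, because $u_j(g)>0$.

By density, choose $f_3,\dots,f_d\in K^\times$ such that the $w(\psi f_i)$ are a basis of $\mathbb Z_\ell^{d-2}$. The determinant of $f,g,f_3,\dots,f_d$ against a basis of $I_{u_j}$ is a unit times $n_ji_jm_j$. These numbers are nonzero and tend to $0$, contradicting Lemma 2.6, 1). $\square$

## 4. Comparing models and multiplicities

### 4.1. Positivity

**Lemma 4.1.** *All ratios $\epsilon_{v_1}/\epsilon_{v_2}$ are positive rational numbers.*

*Proof.* Any two prime divisors of $S$ are components of a connected snc divisor on some model. So we may assume that $v'_1,v'_2$ meet transversally, with equations $y_1,y_2$ at a generic point of their intersection. For primitive $m\in\mathbb Z_{\ge0}^2$, let $v'_m$ be the monomial prime divisor with weights $m$.

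Choose $f_1,f_2\in R$ with $\psi f_i\equiv y_i$ modulo $\ell$-th powers. By Key Lemma 3.2 and (2.1), the quadrant is a finite union of rational cones, on each of which $m\mapsto(v'_m(\psi f_i))_i$ is given by a matrix $M\equiv1\bmod\ell$. On such a cone,
$$Mm=\epsilon_{v_m}n_m,\qquad n_m=(v_m(f_1),v_m(f_2))\in\mathbb Z^2_{\ge0}.$$

Let $m_1,m_2$ span its boundary rays, and put $\lambda=\epsilon_{v_{m_2}}/\epsilon_{v_{m_1}}$. The vectors $n_{m_1},n_{m_2}$ are independent. For all rational $a,b>0$, the vector $an_{m_1}+b\lambda n_{m_2}$ is proportional to a vector in $\mathbb Z_{\ge0}^2$. This forces $\lambda\in\mathbb Q$. If $\lambda<0$, the segment from $n_{m_1}$ to $\lambda n_{m_2}$ contains rational points with coordinates of opposite signs, which is impossible. Now pass from cone to cone. $\square$

After rescaling $\Phi$, we assume that all $\epsilon_v\in\mathbb Q_{>0}$.

### 4.2. Models

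**Proposition 4.2.** *Let $Y$ be a model of $R$. For every sufficiently high snc model $Y'$ of $S$, there is a continuous surjection $\rho:Y'\to Y$ taking the centre of each $v'$ to the centre of $v$. It has the following properties.*

1. *If $f\in K^\times$ is regular at $\rho(y')$, then $\operatorname{div}\psi f$ is effective at $y'$. It passes through $y'$ iff $f$ vanishes at $\rho(y')$.*
2. *One has $\rho^{-1}(Y_0)=Y'_0$, and preimages of connected closed sets are connected.*
3. *There is a regular open $W\subset Y$, with complement of codimension at least two, such that $\rho^{-1}(W)\to W$ is a homeomorphism.*

*Proof.* Write $Y$ as the normalized blow-up of $(g_0,\dots,g_n)$, with affine charts $U_i$. Take $Y'$ so high that the zeros and poles of each $\psi(g_j/g_i)$ are disjoint. Then $Y'$ is covered by the open sets $U'_i$ on which all $\operatorname{div}\psi(g_j/g_i)$ are effective.

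If $v'$ is centred on $U_i'$, then $v$ is centred on $U_i$. So $\operatorname{div}\psi f$ is effective on $U'_i$ for all nonzero $f\in\mathcal O(U_i)$. By (2.1), $v(f)>0$ iff this divisor contains the centre of $v'$. Every nongeneric point of a model is the centre of a prime divisor. This defines $\rho$ and proves continuity, surjectivity and 1).

In the same way we get $\rho':Y_2\to Y'$, with $Y_2$ an snc model dominating $Y$. The composite $\pi=\rho\rho'$ is the birational morphism $Y_2\to Y$, and $\rho^{-1}(Z)=\rho'(\pi^{-1}Z)$. So 2) follows from Lemma 3.1 and Zariski's theorem. For 3), let $W$ be the locus over which $\pi$ is an isomorphism. The inverse of $\rho$ there is $\rho'\pi^{-1}$. $\square$

### 4.3. Curves and the product formula

A *curve* of $R$ is a valuation $c$ dominating $R$, with $cK\cong\mathbb Z^{d-1}$ and $\operatorname{td}(Kc|k)=1$. The flags $u$ with $I_c\subset I_u$ are its refinements. They correspond to the points $p$ of the smooth projective curve with function field $Kc$.

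Conversely, let $u_1,u_2$ be flags such that $I_{u_1}\cap I_{u_2}$ has rank $d-1$. This intersection is $I_c$ for their finest common coarsening $c$. If $c$ were not a curve, Fact 2.1 would make $Kc$ a finite extension of $\kappa(\mathfrak p)$ with $\dim R/\mathfrak p=1$. Since $R/\mathfrak p$ is complete, only one flag would refine $c$.

So Lemma 2.6 gives bijections $c\leftrightarrow c'$ of curves and $p\leftrightarrow p'$ of their points. For $c$-units $f$, one has $\operatorname{ord}_{p'}(\psi f)=\eta_p\operatorname{ord}_p(f)$ with $\eta_p\in\mathbb Z_\ell^\times$. The product formula on $c'$ shows that $p\mapsto\eta_p$ defines a homomorphism from the Picard group to $\mathbb Z_\ell$. Since $\operatorname{Pic}^0$ is divisible, $\eta_p=\eta_c$ is independent of $p$. This use of the product formula is as in [BT2], [P4].

To compare different curves we use the following theorem of Totaro [Tt] and Bogomolov–Pirutka–Silberstein [BPS]. *Given infinitely many pairwise disjoint connected divisors on a smooth projective variety over an algebraically closed field, there is a morphism with connected fibres onto a smooth curve which maps each of them to a point.*

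**Key Lemma 4.3.** *The unit $\eta_c$ is a positive rational number independent of $c$.*

*Proof.* Given curves $c_1,c_2$, choose an snc model on which their centres are one-dimensional. Its hyperplane sections are connected, since the components of its closed fibre have dimension $d-1\ge2$ and meet in dimension $d-2\ge1$. Blow up the base locus of a general pencil. We get a model $Y$ and a morphism $t:Y\to\mathbb P^1_R$ such that all divisors $\{t=a\}$, $a\in\mathbb Q$, are connected.

Call a curve *active* if $t$ has nonconstant residue on it. Then $c_1,c_2$ are active. Take $\rho:Y'\to Y$, and let $F_a$ be the $\mathbb Q$-divisor of zeros of $\psi(t-a)$. By Proposition 4.2, the $F_a$ are connected and pairwise disjoint. They avoid the common polar set $\rho^{-1}\{t=\infty\}$.

If $c$ is active, then for almost all $a$ the residue of $t-a$ has only simple zeros. By (2.1) we obtain:

$(*)$ *The centre of $c'$ is one-dimensional. For almost all $a$, the pull-back of $F_a$ to the smooth curve of $c'$ is $\eta_c$ times a nonzero reduced divisor.*

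In particular $\eta_c\in\mathbb Q_{>0}$. Conversely, every irreducible one-dimensional subvariety of $Y'_0$ is the centre of some curve $c'$. If it meets infinitely many $F_a$, then $c$ is active.

Let $E'$ be a component of $Y'_0$ containing the centre of $c'$ for an active $c$. The quoted theorem gives $h:E'\to B$ contracting the connected components of all $F_a\cap E'$. In characteristic $0$, almost all fibres of $h$ are smooth and irreducible. So $F_a|_{E'}=h^*(\sum_i\lambda_{a,i}b_{a,i})$ for almost all $a$, where the points $b_{a,i}$ are all distinct.

The curve of $c'$ maps onto $B$ with finitely many branch points. So $(*)$ gives $\lambda_{a,i}=\eta_c$ for almost all $a$. Hence $\eta_c$ is the same for all active $c$ with $c'$ centred in $E'$.

Finally, $F_a\cap Y'_0$ is connected, and for almost all $a$ it meets the centres of $c'_1$ and $c'_2$. There is therefore a fixed chain of components of $Y'_0$ joining these centres, in which each intersection of consecutive members has a component meeting infinitely many $F_a$. A general complete intersection curve in that component also meets infinitely many $F_a$. Going along the chain gives $\eta_{c_1}=\eta_{c_2}$. $\square$

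We rescale $\Phi$ once more, so that all $\eta_c=1$.

**Proposition 4.4.** *For every prime divisor $v$, one has $\epsilon_v=1$.*

*Proof.* By symmetry it suffices to show that $\epsilon_v\in\mathbb Z$. Choose $f$ with $v(f)=1$. Choose a $v$-unit $h$, lying in $\mathfrak m$ if $v$ is not vertical and having nonconstant residue otherwise. Take a model $Y'$ on which $v'$ is a divisor $D'$, and on which $D'$, $Y'_0$, $\operatorname{div}\psi f$ and $\operatorname{div}\psi h$ together have snc support.

Some component $D'_1$ of $\operatorname{div}\psi h$ satisfies $\emptyset\ne D'\cap D'_1\subset Y'_0$. If $v$ is not vertical, any component of $Y'_0$ meeting $D'$ will do. If $v$ is vertical, choose a flag $u$ refining $v$ with $u(h)\ne0$. Then $u'$ is centred on both $D'$ and $\operatorname{div}\psi h$.

Replacing $f$ by $fh^N$ for a suitable $N\in\mathbb Z$, we may assume that $\psi f$ has a pole along $D_1'$. Write its coefficients along $D',D_1'$ as $\delta a,-\delta b$, with coprime positive integers $a,b$.

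Choose a closed point of $D'\cap D'_1$ on no other component. Take regular parameters $y_1,\dots,y_d$ there, with $y_1,y_2$ defining $D',D'_1$. Give them the values $be_1,ae_1,e_2,\dots,e_{d-1}$ in the lexicographically ordered group $\mathbb Z^{d-1}$. This monomial valuation is a curve, with residue field $l(z)$, where $z=y_1^a/y_2^b$. The residue of $\psi f$ has order $\delta$ at $z=0$. Since $\eta_c=1$, this order is an integer. Thus $\epsilon_v=\delta a\in\mathbb Z$. $\square$

## 5. Projective geometry over regular local rings

In this section only, $(A,\mathfrak m)$ and $(A',\mathfrak m')$ are excellent regular local $\mathbb Q$-algebras of dimension at least three. We are given a monoid isomorphism $A/A^\times\to A'/A'^\times$, written $a\mapsto a'$, such that
$$c\text{ is integral over }(a_1,\dots,a_n)\iff c'\text{ is integral over }(a'_1,\dots,a'_n).$$
Powers of the maximal ideal are integrally closed, so $a\in\mathfrak m^N$ iff $a'\in\mathfrak m'^N$.

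Call $(a,b)$ a *reduced pair* if it is a radical ideal of height two. We need a simple local Bertini lemma; compare [Fl].

**Lemma 5.1.** *Let $a,p,q\in\mathfrak m$ be a regular sequence, with $a$ squarefree. Then $(a,p+tq)$ is a reduced pair for almost all $t\in\mathbb Q$.*

*Proof.* By excellence we may assume that $A$ is complete. Put $B=A/(a)$. A height one prime $\mathfrak q$ of $B$ contains $p+tq$ for at most one $t$, and then $q\notin\mathfrak q$. So we may disregard finitely many $\mathfrak q$.

On each component of $\operatorname{Spec}B$, the function $p/q$ is transcendental over the coefficient field. Write the component as a finite cover of a power series ring. One of the partial derivatives $\partial$ satisfies $\partial(p/q)\ne0$. For almost all $\mathfrak q$, the ring $B_{\mathfrak q}$ is a discrete valuation ring stable under $\partial$, in which $\partial(p/q)$ is a unit. Then $p/q+t\notin\mathfrak q^2B_{\mathfrak q}$. So the unmixed ideal $(a,p+tq)$ is generically reduced, hence radical. $\square$

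**Lemma 5.2.** *One has $c\in(a_1,\dots,a_n)$ iff $c'\in(a'_1,\dots,a'_n)$.*

*Proof.* **Step 1.** Let $(a,b)$ be a reduced pair. Then $a',b'$ are coprime, and the integral closure of $(a',b')$ is radical. At each minimal prime, $(a',b')$ is therefore a parameter ideal of multiplicity one, hence the maximal ideal. So $(a',b')$ is a reduced pair, and the lemma holds for $(a,b)$.

**Step 2.** Fix $N$, and write $b\sim b_1$ if $(b')+\mathfrak m'^N=(b_1')+\mathfrak m'^N$. This relation is compatible with products. We claim that $b\equiv b_1\bmod\mathfrak m^N$ implies $b\sim b_1$. We may assume that both are nonzero nonunits.

If $e\in\mathfrak m^N$ and $(b,e)$ is a reduced pair, then $b+e$ is squarefree, and $b\sim b+e$ by Step 1. Replace each prime factor $\pi$ of $b$ by $\pi+\lambda e$, where $(\pi,e)$ is such a pair and $\lambda\in\mathbb Q$ is general. The product is squarefree, and both congruent and equivalent to $b$. So we may assume that $b,b_1$ are squarefree.

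By prime avoidance, choose $p,q\in\mathfrak m^N$ such that $b,p,q$ and $b_1,\,b-b_1+p,\,q$ are regular sequences. For general $t$ and $e=p+tq$, both $(b,e)$ and $(b_1,b-b_1+e)$ are reduced pairs. Hence $b\sim b+e\sim b_1$.

**Step 3.** Given $a,b\in\mathfrak m$, the same construction gives a reduced pair congruent to $(a,b)$ modulo $\mathfrak m^N$. Steps 1 and 2 give $(a+b)'\in(a',b')+\mathfrak m'^N$ for every $N$. So $(a+b)'\in(a',b')$. Induction and symmetry finish the proof. $\square$

Thus the ideals of $A$ and $A'$ correspond, compatibly with sums, products and heights. For a regular sequence $a,b\in\mathfrak m$ and $r\in A$, we can write
$$a'\equiv\mu_r\,b'\pmod{(a+rb)'}.\tag{5.1}$$
Here $\mu_r$ is unique modulo $(a',b')$, and $\mu_1$ is a unit. The ratio $\mu_r/\mu_1$ does not depend on the representatives $a',b'$.

**Proposition 5.3.** *There is a unique isomorphism of completions $\phi:\widehat A\to\widehat{A'}$ such that*
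$$\phi(r)\equiv\mu_r/\mu_1\pmod{\mathfrak m'^N}$$
*for all $N$, all $r\in A$ and all regular sequences $a,b\in\mathfrak m^N$. Moreover, $\phi(r)$ is a unit multiple of $r'$.*

*Proof.* Let $I$ be generated by a regular sequence of length three in $\mathfrak m^N$, and let $I'$ be the corresponding ideal. The modules $I/\mathfrak m^NI$ and $I'/\mathfrak m'^NI'$ are free of rank three over $A/\mathfrak m^N$ and $A'/\mathfrak m'^N$. Lemma 5.2 gives a bijection of their rank one direct summands which preserves the relation $p_1\subset p_2+p_3$ in both directions.

By the fundamental theorem of projective geometry over commutative rings [OS], such a bijection comes from a semilinear isomorphism. Let $\phi_N:A/\mathfrak m^N\to A'/\mathfrak m'^N$ be its ring isomorphism. For any two of the three generators, comparing coefficients in (5.1) gives $\phi_N(r)=\mu_r/\mu_1$.

So regular triples with a common pair give the same $\phi_N$. By prime avoidance, any two regular pairs in $\mathfrak m^N$ are linked by a chain of such triples. Hence $\phi_N$ is independent of choices, and $\phi=\varprojlim\phi_N$ exists.

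Put $c=a+rb$. From $(a,c)=(rb,c)$ we get $(\mu_rb',c')=(r'b',c')$, hence $(\mu_r,c')=(r',c')$. So $\phi(r)$ and $r'$ generate the same ideal modulo every $\mathfrak m'^N$. $\square$

## 6. Proof of Theorem 1.3

### 6.1. Preparation for the proof

In the situation of Proposition 4.2, call a closed point $P\in W$ *good*, and let $P'$ be its preimage. Then $v$ is centred at $P$ iff $v'$ is centred at $P'$.

Send $f\in K^\times$ to a local equation $f'$ of $\operatorname{div}\psi f$ at $P'$. By Proposition 4.4 and Fact 2.1, 3), this map and its analogue for $\psi^{-1}$ are inverse to each other modulo units, and the hypothesis of Section 5 holds. We get an isomorphism
$$\phi_P:\widehat{\mathcal O}_P\to\widehat{\mathcal O}_{P'}$$
which depends only on the ring $\mathcal O_P$.

To show that $\phi_P(R)\subset L$, we must allow for divisors $\operatorname{div}\psi f$ which are not known to be principal. Put $\mathcal L_f=\mathcal O_{Y'}(\operatorname{div}\psi f)$. The degree of $\mathcal L_f$ on any curve in $Y'_0$ is divisible by every $\ell^n$. So $\mathcal L_f$ is numerically trivial.

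**Lemma 6.1.** *Let $X'=Y'\setminus Y'_0$, and fix a closed point $y\in Y'$. There is a constant $C$ such that every numerically trivial line bundle $\mathcal L$ on $Y'$ satisfies:*

1. *$H^1(X',\mathcal L)$ is killed by some $e\in S$ with $\operatorname{ord}_y(e)\le C$;*
2. *$H^0(X',\mathcal L)=H^0(Y',\mathcal L)$.*

*Proof.* We use Fujita's vanishing theorem over a Noetherian base [Ke]: for $\mathcal F$ coherent and $\mathcal H$ ample, there is $m$ such that $H^1(\mathcal F\otimes\mathcal H^m\otimes\mathcal N)=0$ for all nef $\mathcal N$.

Take for $\mathcal F$ the ideal of $y$, and for $\mathcal H$ an ample invertible ideal. We get sections $s^\pm$ generating $\mathcal L^{\pm1}\otimes\mathcal H^m$ at $y$. Their product lies in $S$, and its order at $y$ is independent of $\mathcal L$. Multiplication by it factors as $\mathcal L\to\mathcal O\to\mathcal L$.

So for 1) it suffices that $H^1(X',\mathcal O)$ has nonzero annihilator. Let $\pi:X'\to\operatorname{Spec}S\setminus\{\mathfrak n\}$ be the projection. There is an exact sequence
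$$0\to H^2_{\mathfrak n}(S)\to H^1(X',\mathcal O)\to H^0(R^1\pi_*\mathcal O).$$
The sheaf $R^1\pi_*\mathcal O$ is coherent and torsion. The Matlis dual of $H^2_{\mathfrak n}(S)$ is a finite module of dimension at most $2<d$. This proves 1).

To 2): Let $\mu\in H^0(X',\mathcal L)$, and let $E'$ be a component of $Y'_0$. Working at a point of $E'$, we get sections $s_j$ of $\mathcal L^{-j}$ with bounded order along $E'$. Since $\mu^js_j\in H^0(X',\mathcal O)=S$ for all $j\geq1$, the section $\mu$ has no pole along $E'$. $\square$

### 6.2. Globalizing the local isomorphisms

**Key Lemma 6.2.** *Let $Y$ be the normalized blow-up of an $\mathfrak m$-primary ideal $J$, and let $P_1,P_2\in Y$ be good points. For each $r\in R$, the elements $\phi_{P_1}(r)$ and $\phi_{P_2}(r)$ lie in $L$ and are equal.*

*Proof.* **Step 1: two auxiliary sections.** Put
$$\mathcal O_Y(1)=J\mathcal O_Y,\qquad T_0=Y_0\setminus W,\qquad T'=Y'\setminus\rho^{-1}(W).$$
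Then $\dim T_0\le d-2$. Fix $N$. For $n\gg0$, the sheaf $\mathfrak m_{P_1}^N\mathfrak m_{P_2}^N\mathcal O_Y(n)$ is globally generated. Choose two sections $a,b\in R$ of it, one after the other, such that their common zero set $Z$ as sections of $\mathcal O_Y(n)$ satisfies
$$\operatorname{codim}Z=2,\qquad\dim(Z\cap T_0)\le d-4,\qquad\operatorname{codim}_{Y'}(\rho^{-1}Z\cap T')\ge3.$$
Negative dimension means that the set is empty. By Proposition 4.2, 1), preimages of Cartier divisors under $\rho$ are supports of Cartier divisors. So each choice only requires nonvanishing at finitely many points other than $P_1,P_2$.

**Step 2: ideals on $X'$.** For nonzero $f\in R$, let $s_f$ be the canonical section of $\mathcal L_f$. Put $c=a+rb$ and $c_1=a+b$. The pairs
$$(s_a,s_b),\qquad(s_b,s_c),\qquad(s_a,s_{c_1})$$
have the same zero set $\rho^{-1}(Z)\cap X'$ on $X'$. We claim that they define the same ideal sheaf there.

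A generic point $z'$ of this set has codimension at most two, so $z'\notin T'$. Hence $\rho(z')$ is a generic point of $Z$, and $z'$ has codimension two. The closure of $\rho(z')$ meets $Y_0$ in dimension at least $d-3$, so it contains a good point $P$. Lemma 5.2 shows that the three ideals agree at $P'$, and thus at $z'$. They are unmixed, being local complete intersections. The claim follows.

**Step 3: approximation with bounded denominators.** Let $\mathcal I$ be this ideal sheaf. On $X'$ we have the Koszul sequence
$$0\to\mathcal L_{a/bc}\to\mathcal L_{a/b}\oplus\mathcal L_{a/c}\to\mathcal I\otimes\mathcal L_a\to0,$$
and a similar one for $(s_a,s_{c_1})$. By Lemma 6.1 with $y=P'_1$, there are $e_1,e_2\in S$ of order at most $C$ at $P_1'$, and identities of sections on all of $Y'$:
$$e_1s_a=\mu\,s_b+\mu^*s_c,\qquad e_2s_b=\nu\,s_a+\nu^*s_{c_1}.$$
Here $\mu$ and $\nu$ are sections of the inverse bundles $\mathcal L_{a/b}$ and $\mathcal L_{b/a}$. So $\mu\nu\in S$.

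At $P_i$, divide $a,b$ by a local generator of $J^n\mathcal O_Y$. This gives a regular sequence in $\mathfrak m_{P_i}^N$. Cancel the corresponding factor in the two identities and compare them with (5.1). Proposition 5.3 gives
$$\mu\nu\equiv e_1e_2\,\phi_{P_i}(r)\pmod{\mathfrak m_{P'_i}^N},\qquad i=1,2.$$

**Step 4: passage to the limit.** Consider the decreasing sequence of submodules
$$M_N=\{(e,s)\in S^2:\ s\equiv e\,\phi_{P_i}(r)\bmod\mathfrak m_{P'_i}^N\text{ for }i=1,2\}.$$
The constant $C$ is independent of $N$, so no $M_N$ lies in $\mathfrak n^{2C+1}S^2$. Chevalley's lemma says that a decreasing sequence of submodules of a finite module over a complete local ring, with zero intersection, tends to zero adically. Hence $\bigcap M_N$ contains some $(e,s)\ne0$. Then $e\ne0$, and $\phi_{P_i}(r)=s/e$ for both $i$. $\square$

### 6.3. Concluding the proof

Any two vertical prime divisors appear together on a model as in Key Lemma 6.2. Indeed, take an ideal whose normalized blow-up contains both, and add a high power of $\mathfrak m$. General closed points of these divisors are good. Two models containing the same divisor agree near its general points.

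It follows that the maps $\phi_P|_R$ all define the same embedding $\phi:K\to L$. By Proposition 5.3,
$$v'(\phi f)=v'(\psi f)=v(f)\tag{6.1}$$
for all vertical $v$. Fact 2.1, 3) and formula (2.1) extend this to all prime divisors.

**Claim 1.** *A field endomorphism $\alpha$ of $K$ with $\alpha(f)/f\in R^\times$ for all $f\ne0$ is the identity.*

Let $a,b\in\mathfrak m^N$ be a regular sequence, and let $r\in R$. Write $\alpha(a)=u_aa$, $\alpha(b)=u_bb$ and $\alpha(a+rb)=u(a+rb)$. Then $(u_a-u)a=(ur-\alpha(r)u_b)b$. Hence $\alpha(r)u_b\equiv ru_a$ modulo $(a,b)$. The case $r=1$ gives $u_a\equiv u_b$. So $\alpha(r)\equiv r\bmod\mathfrak m^N$ for all $N$, which proves the claim.

The same construction for $\psi^{-1}$ gives an embedding $L\to K$. By (6.1) and Claim 1, it is inverse to $\phi$. So $\phi$ is an isomorphism $R\to S$.

**Claim 2.** *One has $\psi f=\phi f$ in $\widehat L$ for all $f\in K^\times$.*

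Put $\theta(f)=\psi f/\phi f$. By (6.1) its divisor on an snc model $Y'$ is zero. So $\theta(f)$ modulo $\ell^n$ defines a connected étale Kummer cover of $Y'$.

Let $D'$ be a general hyperplane section of $Y'$. It is regular. The argument at the start of Key Lemma 4.3 shows that $D'$ and its preimage in any connected finite étale cover are connected, hence irreducible. Let $v'$ be its valuation.

For $f\in1+\mathfrak m_v$, both $\psi f$ and $\phi f$ are killed by $D_{v'}$. So the Kummer cover splits completely over $D'$, and is therefore trivial. Thus $\theta$ kills $1+\mathfrak m_v$. For two distinct hyperplane sections we have $(1+\mathfrak m_{v_1})(1+\mathfrak m_{v_2})=K^\times$. This proves the claim.

Undoing the rescalings of $\Phi$ gives the required pair $(\epsilon,\phi)$. If $(\epsilon_1,\phi_1)$ is another pair, then $\phi_1^{-1}\phi$ preserves every $\mathbb Z_\ell v$, and hence every prime divisor. By Claim 1 it is the identity, and so $\epsilon_1=\epsilon$. This proves Theorem 1.3. $\square$

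## 7. Final comments/Open questions

The hypothesis $d\ge3$ enters in Key Lemmas 3.2 and 4.3, in Section 5 and in Lemma 6.1. Nothing is asserted here about surface germs. The proof also leaves the following questions open.

1. Does Theorem 1.3 hold in positive or mixed characteristic, up to perfection? Characteristic $0$ is used for resolution, in Key Lemma 4.3 and in Lemma 5.1.
2. Does the mod-$\ell$ abelian-by-central quotient suffice, as it does for function fields [O2]?
3. Does Theorem 1.2 hold for arbitrary residue fields of characteristic $0$?
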